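\documentclass{llncs}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newcommand{\NP}{\ensuremath{\mathsf{NP}}}
\newcommand{\coNP}{\ensuremath{\mathsf{coNP}}}
\newcommand{\PSPACE}{\ensuremath{\mathsf{PSPACE}}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\wt}[1]{\lVert #1\rVert}
\DeclareMathOperator{\dom}{dom}

\begin{document}
\pagestyle{plain}

\title{Nonperiodic Satisfiability of Constant-Free Word Equations is NP-Complete}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
We show that if a system of constant-free word equations of size $n$ has a nonperiodic solution, then it has one of length $2^{\Oh(n^3)}$. It follows that deciding the existence of a nonperiodic solution is \NP-complete. The problem was known to be \NP-hard (Saarela 2020) and in \PSPACE, and the known length bound was doubly exponential.

We restrict neither the number of variables nor the number of their occurrences. The proof follows an Euler characteristic along Makanin's transformation and shortens the solution each time this number changes. As an application, it is \NP-complete to decide whether a nonperiodic morphism can map a given word to a square, or to a nonprimitive word.
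\end{abstract}

\section*{Introduction}
A word equation without constants always has solutions: choose lengths that balance the two sides and fill all variables with powers of one word. Such solutions are called \emph{periodic}, and the basic question about a constant-free equation is whether it has any other. The equation $XY=YX$ has none, and by a classical theorem of Lyndon and Sch\"utzenberger~\cite{LS} neither has $X^kY^m=Z^r$ for $k,m,r\geq 2$. Let \emph{NonperiodicSat} be the problem of deciding whether a given system of constant-free equations has a nonperiodic solution.

This problem reduces to the satisfiability of equations with constants, and its known upper bounds come from that reduction. It is decidable by Makanin's theorem~\cite{Mak}. Plandowski proved that a satisfiable equation has a solution of doubly exponential length~\cite{Pl99}, and then that satisfiability is in \PSPACE~\cite{Pl04}. Earlier, Plandowski and Rytter~\cite{PR} had shown that satisfiability can be verified in time polynomial in the size of the equation and the logarithm of the length of a shortest solution. The recompression method of Je\.z~\cite{Jez} gives all three results. Thus a singly exponential length bound would place satisfiability in \NP, as conjectured in~\cite{PR}. Membership in \NP{} has been obtained under restrictions on the occurrences of variables. Day and Manea~\cite{DM} proved it for equations in which each variable occurs at most once on each side, and Yonemoto~\cite{Yon} extended this to quadratic equations with one linear side.

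The complexity of NonperiodicSat itself was studied by Saarela~\cite{Saa20}, who proved that it is \NP-hard. He also showed that general satisfiability reduces to a very similar question: does a constant-free equation have a solution in which two \emph{prescribed} variables do not commute? Later he connected NonperiodicSat with the problem of mapping a word to a power by a nonperiodic morphism~\cite{Saa25}. These problems remained between \NP-hardness and \PSPACE.

In the present paper we close the gap for NonperiodicSat and for the problems about powers. We prove a singly exponential bound on the length of a shortest nonperiodic solution, for arbitrary constant-free systems. Our shortening may erase variables and may change which pairs of variables commute. Hence it does not apply to a prescribed pair, and we do not settle the conjecture for equations with constants.

\subsubsection*{Outline}
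In Section~\ref{sec:prelim} we associate a graph with each vector of lengths and read nonperiodicity from its components. The Euler characteristic of this graph is a linear function of the lengths. In Section~\ref{sec:main} we state two lemmas and derive the length bound from them. The first, proved in Section~\ref{sec:transform}, says that Makanin's transformation changes the Euler characteristic only linearly many times and produces only systems with small cones of lengths. The second, proved in Section~\ref{sec:shorten}, is the main new ingredient: a nonperiodic solution can be replaced by one whose length is controlled by the Euler characteristic. The consequences for complexity are collected in Section~\ref{sec:appl}.

\section{Preliminaries}\label{sec:prelim}
We first recall the two results on word equations that the proof uses. Then we express nonperiodicity in terms of lengths.

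\subsection{Word equations}
A \emph{system} $E$ consists of a finite set $\Omega$ of variables and a list of equations $U_j=V_j$, $1\leq j\leq e$, with $U_j,V_j\in\Omega^*$. A \emph{solution} is a morphism $\sigma$ from $\Omega^*$ to a free monoid such that $\sigma(U_j)=\sigma(V_j)$ for all $j$. Its \emph{length} is $\sum_X|\sigma(X)|$. It is \emph{periodic} if all $\sigma(X)$ are powers of one word or, equivalently, if they commute pairwise. The \emph{size} of $E$ is $n=\sum_j|U_jV_j|$. In an input system we assume that each variable occurs in an equation, since we can add $X=X$.

Constants appear only in the next two propositions. These are usually stated for a single equation; a system with constants can be encoded in one equation of linear size with the same solutions.

\begin{proposition}[\cite{KP}]\label{prop:exp}
There is a constant $c$ such that every satisfiable system with constants of size $n$ has a solution in which no value of a variable contains a factor $z^k$ with $z$ nonempty and $k>2^{cn}$.
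\end{proposition}

\begin{proposition}[\cite{PR,Jez}]\label{prop:verify}
There is a nondeterministic algorithm that accepts only satisfiable systems with constants, and that accepts a system of size $n$ with a solution of length $N$ in time polynomial in $n$ and $\log N$.
\end{proposition}

For $X,Y\in\Omega$ let $E_{X,Y}$ be $E$ together with the equations
\[
XY=ZaZ_a,\qquad YX=ZbZ_b,
\]
where $a\neq b$ are constants and $Z,Z_a,Z_b$ are new variables. A solution of $E_{X,Y}$ restricts to a nonperiodic solution of $E$. Conversely, after renaming letters, a nonperiodic solution of $E$ of length $N$ extends to a solution of some $E_{X,Y}$ of length $\Oh(N)$.

\subsection{Length vectors and position graphs}
For $x\in\mathbb R^\Omega$ and $U=X_1\cdots X_k$ put $x(U)=x_{X_1}+\dots+x_{X_k}$. The \emph{cone} of $E$ is the set of all $x\geq 0$ with $x(U_j)=x(V_j)$ for all $j$. By a \emph{vector} of $E$ we mean an integer point of its cone. A solution $\sigma$ has a \emph{length vector} $(|\sigma(X)|)_X$ and, for each letter $a$, a \emph{letter vector} $(|\sigma(X)|_a)_X$. All of them are vectors of $E$.

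The \emph{position graph} $G(x)$ of a vector $x$ is the usual tool for filling in a solution with given lengths, see e.g.~\cite{KMP}. Its vertices are the \emph{positions} $(X,i)$ with $X\in\Omega$ and $0\leq i<x_X$. Replace each variable in $U_j$ and in $V_j$ by the sequence of its positions. For each $j$ and each $0\leq k<x(U_j)$ there is an edge joining the entries with index $k$ in these two sequences. Loops and multiple edges are kept. The \emph{weight} and the \emph{Euler characteristic} of $x$ are
\[
\wt x=\sum_X x_X+\sum_j x(U_j),\qquad \chi(x)=\sum_X x_X-\sum_j x(U_j).
\]
Both are linear in $x$, and $|\chi(x)|\leq\wt x$. Moreover, $\chi(x)$ is the number of components of $G(x)$ minus the number of its independent cycles.

The solutions with length vector $x$ are the labellings of the positions that are constant on components. The \emph{generic solution} gives each component its own letter. Erasing letters from it shows that a union of components is isomorphic to $G(y)$, where $y$ is the sum of their letter vectors. We identify a component with its letter vector. A nonzero vector is \emph{connected} if its graph is connected, and it is \emph{split} if it has two components that are not proportional.

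\begin{example}
For $XY=YZ$ the vector $(2,1,2)$ has the generic solution $X=ab$, $Y=a$, $Z=ba$. Its components are $(1,1,1)$ and $(1,0,1)$, so it is split.
\end{example}

\begin{lemma}\label{lem:split}
For a nonzero vector $x$ the following are equivalent.
\begin{enumerate}
\item $x$ is split.
\item $G(x)$ has more than $\gcd(x)$ components.
\item Some solution with length vector $x$ has two nonproportional letter vectors.
\item Some solution with length vector $x$ is nonperiodic.
\end{enumerate}
In particular, a vector proportional to a connected vector is not split.
\end{lemma}
\begin{proof}
Write $x=dx_0$ with $d=\gcd(x)$. Then $G(x)$ consists of $d$ disjoint copies of $G(x_0)$, one for each residue of $i$ modulo $d$. Hence a connected vector has $d=1$.

If $x_0$ is connected, there are $d$ components, all equal to $x_0$. In any solution the letter at $(X,i)$ then depends only on $i \bmod d$, so all four statements fail. Otherwise a component of $x_0$ is a nonzero vector below $x_0$ and different from it. As $\gcd(x_0)=1$, it is not proportional to $x_0$. So 1 and 2 hold, and the generic solution witnesses 3. It also witnesses 4, because the letter vectors of a periodic solution are proportional.
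\qed
\end{proof}

Giving one suitable component the letter $a$ and all others the letter $b$ shows that two letters always suffice.

\section{Length of nonperiodic solutions}\label{sec:main}
In this section we state the two technical lemmas and deduce the length bound. Their proofs are independent of each other and are given in Sections~\ref{sec:transform} and~\ref{sec:shorten}.

\subsection{Transforming the system}
The systems that we construct may be much larger than the input. We control their cones instead of their size.

\begin{definition}
The \emph{generators} of a system are the smallest nonzero vectors on the extreme rays of its cone. A system is \emph{$H$-bounded} if it has a vector with all entries positive and all its generators have weight at most $H$.
\end{definition}

\begin{lemma}\label{lem:transform}
Let $E$ be a system of size $n$ with a nonperiodic solution. Then there are $H=2^{\Oh(n^2)}$, a number $r\leq 2n$ and $H$-bounded systems $E_0,E_0',\dots,E_r,E_r'$ such that:
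\begin{enumerate}
\item if $E_0$ has a split vector of weight $m$, then $E$ has a nonperiodic solution of length at most $m$;
\item for every split vector of $E_i'$ there is a split vector of $E_i$ with the same Euler characteristic;
\item if $E_{i+1}$ has a split vector of weight $m$, then $E_i'$ has one of weight at most $2m$;
\item $E_r'$ has a split vector of weight at most $H+1$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:shorten}
If an $H$-bounded system has a split vector $x$ with $\chi(x)\geq -B$, where $B\geq 1$, then it has a split vector of weight at most $112H^5B$.
\end{lemma}

\paragraph{Discussion}
The system $E_i'$ arises from $E_i$ by a sequence of steps whose number we do not bound. A short solution of $E_i'$ may therefore correspond to a very long solution of $E_i$. Its Euler characteristic is still small, and this is all that Lemma~\ref{lem:shorten} needs. The use of the Euler characteristic as a linear function on a cone is borrowed from Haken's theory of normal surfaces~\cite{Hak}. The same quantity is familiar from the study of systems of partial isometries~\cite{GLP}.

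\subsection{The exponential bound}
\begin{theorem}\label{thm:length}
If a system of constant-free word equations of size $n$ has a nonperiodic solution, then it has one of length $2^{\Oh(n^3)}$.
\end{theorem}
\begin{proof}
Take the systems of Lemma~\ref{lem:transform} and go through them backwards. Suppose that $E_i'$ has a split vector of weight $m$. Then $E_i$ has a split vector with Euler characteristic at least $-m$, and by Lemma~\ref{lem:shorten} it has one of weight at most $112H^5m$. If $i>0$, it follows that $E_{i-1}'$ has one of weight at most $224H^5m$. We start with $m\leq H+1$. Thus $E$ has a nonperiodic solution of length at most $(224H^5)^{2n+1}(H+1)=2^{\Oh(n^3)}$.
\qed
\end{proof}

An exponential bound is necessary. The system $X_{i+1}=X_iX_i$, $Y_{i+1}=Y_iY_i$, for $1\leq i<k$, has size $\Oh(k)$, and its shortest nonperiodic solution has length at least $2^k$.

\section{Transformation step}\label{sec:transform}
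In this section we prove Lemma~\ref{lem:transform}. The step is a form of Makanin's transformation~\cite{Mak}. The chains that control it are adapted from the convex chains used in the analysis of his algorithm by Guti\'errez~\cite{Gut} and Diekert~\cite{Die}. We give full proofs, since we have to follow the Euler characteristic and the whole cone.

Fix $E$ as in Lemma~\ref{lem:transform}. Apply Proposition~\ref{prop:exp} to a satisfiable $E_{X,Y}$ and restrict the solution to $\Omega$. Let $\sigma$ be the generic solution of $E$ with the same length vector. By Lemma~\ref{lem:split} it has two nonproportional letter vectors. The former solution is a letter-to-letter image of $\sigma$, so $\sigma$ obeys the same bound on exponents. The word
\[
w=\sigma(U_1V_1\cdots U_eV_e)
\]
is a product of $n$ values of $\sigma$. Hence there is an integer $P=2^{\Oh(n)}$ such that every factor of $w$ with a period $q$ is shorter than $Pq$. For $0\leq p\leq q\leq|w|$ let $w[p,q]$ be the factor that starts after $p$ letters and ends after $q$ letters.

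\subsection{Arrangements}
\begin{definition}
An \emph{arrangement} consists of
\begin{itemize}
\item a set of \emph{points}, contained in $\{0,\dots,|w|\}$; the least point is the \emph{front};
\item a subset of the points, called \emph{marks}, which contains the front;
\item finitely many \emph{links}, grouped into pairs $\tau,\tau^{-1}$ of mutually inverse maps.
\end{itemize}
A link $\tau$ is a translation $p\mapsto p+s$ from a nonempty set $\dom\tau$ of points to a set of points. We call $s$ its \emph{shift}, and write $l(\tau)$ and $r(\tau)$ for the least and the greatest element of $\dom\tau$. We require that $l(\tau)$ is a mark and that $w[l(\tau),r(\tau)]=w[l(\tau)+s,r(\tau)+s]$.
\end{definition}

Whenever we modify a link, its inverse is modified accordingly.

The \emph{system of an arrangement} has a variable for each segment between consecutive points. For points $p\leq q$ let $[p,q]$ be the product of the variables between them. For each pair of links choose one member $\tau$, and for all consecutive $p<q$ in $\dom\tau$ take the equation $[p,q]=[\tau p,\tau q]$. The Euler characteristic is then
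\begin{equation}\label{eq:chi}
\chi(x)=\sum_X x_X-\sum_{\{\tau,\tau^{-1}\}}x\bigl([l(\tau),r(\tau)]\bigr).
\end{equation}
The \emph{reference solution} is $[p,q]\mapsto w[p,q]$. All entries of its length vector are positive.

\subsubsection{The initial arrangement.}
Its points are the endpoints in $w$ of the occurrences of variables, and all of them are marks. For each equation with $\sigma(U_j)$ nonempty, a link maps the two endpoints of $\sigma(U_j)$ to those of $\sigma(V_j)$. For each variable with a nonempty value, the two endpoints of each occurrence but the last are linked to those of the next occurrence. There are at most $n+1$ marks and at most $2n$ pairs of links. The system $E_0$ of this arrangement is $E$ with some variables erased and the others copied. So item~1 of Lemma~\ref{lem:transform} holds, and the reference solution has two nonproportional letter vectors.

\subsubsection{Deletions and steps.}
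A link is \emph{degenerate} if its shift is zero or its domain is a single point. A \emph{deletion} removes one degenerate link and its inverse.

Suppose that no link is degenerate and that $l(\tau)=F$ for some link $\tau$, where $F$ is the front. Among these links choose a \emph{carrier} $\gamma$ with the greatest $r(\gamma)$. Its shift $s$ is positive. Let $F'$ be the minimum of $r(\gamma)$ and the least mark after $F$. Since $F+s=l(\gamma^{-1})$ is a mark, we have $F<F'\leq F+s$. A \emph{step} consists of two parts.
\begin{description}
\item[Transfer.] For every link $\tau\neq\gamma$ with $l(\tau)=F$, add $\dom\tau$ to $\dom\gamma$ and make $p+s$ a point for each $p\in\dom\tau$. Replace $\tau$ by the link $\tau'\colon p+s\mapsto\tau p$.
\item[Cut.] Add each point $p\leq F'$ to $\dom\gamma$ and make $p+s$ a point. Make $F'$ and $F'+s$ marks. Then remove all points $p<F'$ from the arrangement and from $\dom\gamma$.
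\end{description}
After the transfer
\begin{equation}\label{eq:left}
l(\tau)\geq F'\quad\text{for every link }\tau\neq\gamma,
\end{equation}
as $l(\tau)$ is a mark different from $F$. So the step yields an arrangement with front $F'$.

Starting from the initial arrangement, we perform a deletion whenever possible and a step otherwise, until neither applies. This process ends, since a deletion removes a pair of links and a step advances the front without adding a pair. A step removes the mark $F$ and creates at most one mark, unless $F'=r(\gamma)$. In that case it creates at most two, and $\gamma$ becomes degenerate. Hence there are always at most $K=4n$ marks and at most $K$ links.

\begin{lemma}\label{lem:step}
Let a step turn a system $S$ into $S'$. For every split vector of $S'$ there is a split vector of $S$ with the same Euler characteristic. If the reference solution of $S$ has two nonproportional letter vectors, then so does that of $S'$.
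\end{lemma}
\begin{proof}
Define a morphism $\theta$ from words in the old variables to words in the new ones by
\[
\theta[p,q]=[p+s,q+s]\ \text{ for } p<q\leq F',\qquad
\theta[p,q]=[p,q]\ \text{ for } F'\leq p<q .
\]
Let $\rho$ solve $S'$. Consider $p\leq q$ in the enlarged domain of $\gamma$, just before points are removed. This domain consists of old points and contains $F'$. We have
\begin{equation}\label{eq:carrier}
\rho\theta[p,q]=\rho[p+s,q+s].
\end{equation}
For $q\leq F'$ this is the definition of $\theta$. For $p\geq F'$ it follows from the new equations of $\gamma$. The general case follows by splitting at $F'$.

By~\eqref{eq:carrier}, $\rho\theta$ satisfies the old equations of $\gamma$. For a transferred link $\tau$ and $p<q$ in $\dom\tau$, the equations of $\tau'$ give $\rho\theta[p,q]=\rho[\tau p,\tau q]$. This equals $\rho\theta[\tau p,\tau q]$ by~\eqref{eq:left}. The remaining links are unchanged. So $\rho\theta$ solves $S$. If $\rho$ is the reference solution, then so is $\rho\theta$.

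For a vector $x'$ of $S'$ define its \emph{lift} $x$ by $x_X=x'(\theta X)$. Lifting is linear, and the letter vectors of $\rho\theta$ are the lifts of those of $\rho$. This proves the second claim.

Lifting is injective on the span of the cone. Indeed, $x$ determines the lengths between the surviving old points. Each new point is of the form $p+s$, and $x'([F+s,p+s])=x([F,p])$ by~\eqref{eq:carrier}. So nonproportional letter vectors have nonproportional lifts, and by Lemma~\ref{lem:split} the lift of a split vector is split.

Finally, compare~\eqref{eq:chi} for $x'$ and $x$. The first sum and the term of $\gamma$ both grow by $x([F,F'])$. The terms of $\tau'$ and $\tau$ agree by~\eqref{eq:carrier}, and the other terms are unchanged.
\qed
\end{proof}

\subsection{Bounding the cones}
The number of points grows during the process. We show that every point stays attached to the marks by a linear relation with small coefficients.

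A \emph{jump} is a pair $(\tau,p)$ with $p\in\dom\tau$. It leads from $p$ to $\tau p$, and its \emph{offset} is $p-l(\tau)$. Its \emph{reverse} $(\tau^{-1},\tau p)$ has the same offset. A \emph{chain} is a walk along jumps that ends in a mark and whose offsets are \emph{unimodal}, that is, first nondecreasing and then nonincreasing. The empty walk at a mark is a chain. Note that subsequences of unimodal sequences are unimodal.

\begin{lemma}\label{lem:chains}
In every arrangement of the process, each point is the start of a chain, and for each jump some chain begins with this jump or with its reverse.
\end{lemma}
\begin{proof}
Initially all points are marks, so the claim holds.

\paragraph{Deletion}
If the deleted links have shift zero, omit their jumps from all chains. If their domains are single points, their jumps start at marks, and we end each chain before the first such jump.

\paragraph{Transfer}
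In all chains replace each jump $(\tau,p)$ of a transferred link by the two jumps $(\gamma,p)$, $(\tau',p+s)$, and treat reverse jumps accordingly. The three offsets are equal, so we obtain chains. Consider the chain obtained from the one for $(\tau,p)$. This chain and its tail after one jump serve for the two jumps above, and the tail serves for the point $p+s$.

\paragraph{Cut}
A point $p$ with $F<p<F'$ is not a mark, so its chain is nonempty. By~\eqref{eq:left} we get that $p$ already lies in $\dom\gamma$. Thus the only point that the cut can create is the mark $F'+s$, and the only jumps it can create join the marks $F'$ and $F'+s$. The claim holds for these.

For each surviving point or jump choose, before the cut, a shortest chain as in the claim. It stops at the first mark it can. Also, no jump in it is directly followed by its reverse: we could drop both, or only the first if it is the prescribed one.

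This chain avoids the points $p<F'$. By~\eqref{eq:left} it could enter such a point only by $\gamma^{-1}$ and leave it only by the reverse jump. So it would end there, at the mark $F$. But then it could have stopped at the preceding mark $F+s$.

It remains to check that its offsets $o_1\leq\dots\leq o_j\geq\dots\geq o_h$ stay unimodal. The cut lowers the offsets of the jumps of $\gamma$ and $\gamma^{-1}$ by $\delta=F'-F>0$ and keeps the others. Suppose that $(\gamma,p)$ is preceded by a jump of $\tau$. Then $\tau^{-1}\neq\gamma$, so the preceding offset is $p-l(\tau^{-1})\leq p-F'$, while that of $(\gamma,p)$ is $p-F$. Thus a jump of $\gamma$ exceeds its predecessor, if there is one, by at least $\delta$. In particular its index is at most $j$. Symmetrically, a jump of $\gamma^{-1}$ exceeds its successor by at least $\delta$ and has index at least $j$.

After the cut, the offsets before index $j$ are therefore still nondecreasing, and those after index $j$ are still nonincreasing. The $j$th offset continues the first of these sequences, unless its link is $\gamma^{-1}$. In that case it can be put in front of the second. Either way the offsets are unimodal.
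\qed
\end{proof}

\begin{lemma}\label{lem:bounded}
There is $H=2^{\Oh(n^2)}$ such that all systems of the process are $H$-bounded.
\end{lemma}
\begin{proof}
Consider a chain through points $p_0,\dots,p_h$ with links $\tau_1,\dots,\tau_h$ and offsets $o_1,\dots,o_h$. We first bound the number of indices with $o_i\neq o_{i+1}$. The word
\[
z_i=w[l(\tau_i),p_{i-1}]=w[l(\tau_i^{-1}),p_i]
\]
has length $o_i$. In the nondecreasing part of the chain $z_i$ is a suffix of $z_{i+1}$, since both end at $p_i$. Call a positive difference $o_{i+1}-o_i=l(\tau_i^{-1})-l(\tau_{i+1})$ a \emph{rise}. It is a distance between two marks, so it takes at most $K^2$ values.

Divide the rises into consecutive groups of $K$, leaving fewer than $K$ over. Take a group whose largest rise is $\delta$. It involves $K+1$ jumps with distinct offsets, and two of them, with indices $i<j$, have the same link. Then $z_i$ is both a proper prefix and a suffix of $z_j$. So $z_j$ has the period $o_j-o_i\leq K\delta$, and $o_j<PK\delta$. Each earlier group with largest rise $\delta$ has added at least $\delta$ to the offset. Hence at most $PK$ groups have the same $\delta$, and there are fewer than $K(PK^3+1)$ rises. The nonincreasing part is symmetric. So the offset changes $2^{\Oh(n)}$ times.

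For $x$ in the cone put $\pi(p)=x([F,p])$, where $F$ is the front. The equations of $\tau_i$ give $\pi(p_{i-1})-\pi(l(\tau_i))=\pi(p_i)-\pi(l(\tau_i^{-1}))$. For $h\geq1$ we sum them and get
\[
\pi(p_0)=\pi(p_h)+\pi(l(\tau_1))-\pi(l(\tau_h^{-1}))
+\sum_{i=1}^{h-1}\Bigl(\pi(l(\tau_{i+1}))-\pi(l(\tau_i^{-1}))\Bigr).
\]
If $o_i=o_{i+1}$, the two marks in the $i$th summand coincide. By Lemma~\ref{lem:chains}, each $\pi(p)$ is thus an integer linear form in the values of $\pi$ at the marks. The absolute values of its coefficients add up to at most some $L=2^{\Oh(n)}$. For a mark we take the trivial form.

Use the values at the marks other than $F$ as coordinates. The cone is defined by $\pi(p)\leq\pi(q)$ for points $p<q$, and by $\pi(q)-\pi(p)=\pi(\tau q)-\pi(\tau p)$ for $p,q\in\dom\tau$. In each constraint the absolute values of the coefficients add up to at most $4L$. By Cramer's rule each extreme ray contains a nonzero point with integer coordinates at most $(4L)^K$. This point is a vector of weight at most $(2n+1)L(4L)^K=2^{\Oh(n^2)}$. A vector with positive entries is given by the reference solution.
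\qed
\end{proof}

\subsection{Proof of Lemma~\ref{lem:transform}}
The process makes $r\leq 2n$ deletions. They divide it into $r+1$ sequences of steps, some of which may be empty. Let the $i$th sequence, counted from zero, lead from $E_i$ to $E_i'$. These systems are $H$-bounded by Lemma~\ref{lem:bounded}. Item~1 was noted above, and item~2 follows from Lemma~\ref{lem:step}.

A deletion removes only equations $[p,q]=[p,q]$ on disjoint segments. So $E_i'$ and $E_{i+1}$ have the same solutions, and the weight of a vector in $E_i'$ is at most twice its weight in $E_{i+1}$. This is item~3.

In the last arrangement no link starts at the front, so the first variable $X$ occurs in no equation. By Lemma~\ref{lem:step} the reference solution still has two nonproportional letter vectors. Hence there is a generator $g$ other than the unit vector of $X$. Adding this unit vector to $g$ adds an isolated vertex to $G(g)$. The sum is split and has weight at most $H+1$, which is item~4.
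\qed

\section{Shortening a solution}\label{sec:shorten}
In this section we prove Lemma~\ref{lem:shorten}. A long vector with small Euler characteristic must be made mostly of generators with $\chi\geq 0$. The graph of a connected vector with $\chi\geq0$ has at most one cycle. We show that a single linear condition makes such a vector a component of nearby vectors, which are then split. If the cone is large enough, we can meet this condition. Otherwise we remove repeated turns around the cycle. Two-dimensional cones need a separate argument.

\subsection{Vectors close to a connected vector}
The removal in the next proof is the counterpart for words of undoing a Dehn twist.

\begin{lemma}\label{lem:twist}
Let $g$ be a connected vector with $\chi(g)\geq 0$. There is a linear form $\varphi$ with integer coefficients such that $\varphi(g)=0$ and $|\varphi(y)|\leq\wt g\,\wt y$ for all vectors $y$. It is zero if $\chi(g)>0$. Moreover, let $y$ be a vector not proportional to $g$, and suppose that $\varphi(y)=0$ or that $Ng+y$ is split for some integer $N\geq0$. Then there is a split vector of weight at most $7\wt g^2\wt y$.
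\end{lemma}
\begin{proof}
Consider the edge $d$ of $G(g)$ with index $k$ in the $j$th equation. Direct it from its end $u=(X,i)$ in $U_j$ to its end $v=(X',i')$ in $V_j$. Let $\alpha X$ and $\beta X'$ be the prefixes of $U_j$ and $V_j$ that end with the corresponding occurrences. Then $k=g(\alpha)+i=g(\beta)+i'$. Put $c_d(y)=y(\alpha)-y(\beta)$. We have $c_d(g)=i'-i$ and $|c_d(y)|\leq\wt y$.

The graph $G(g)$ is a spanning tree with at most one \emph{extra} edge. If there is none, put $\varphi=0$. Otherwise go around the unique cycle in the direction of the extra edge, and let $\varphi$ be the sum of the forms $\pm c_d$, with the sign given by the direction of $d$. The sum for $\varphi(g)$ telescopes to zero, and the bound on $|\varphi(y)|$ is clear.

Fix $y$ and put $D=\wt g\,\wt y$. Define integers $h(u)$ by giving one vertex the value $3D$ and requiring $h(v)=h(u)+c_d(y)$ for each tree edge $d$ from $u$ to $v$. Then $2D\leq h(u)\leq 4D$ for all $u$. For the extra edge we have $h(u)+c_d(y)-h(v)=\varphi(y)$.

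Let $N\geq 6D$ and $x=Ng+y$. To $u=(X,i)$ assign the position $\hat u=(X,Ni+h(u))$ of $x$. For an edge $d$ as above, $\hat u$ and $\hat v$ appear in the two sides of the $j$th equation at the indices
\begin{equation}\label{eq:indices}
Nk+y(\alpha)+h(u)\qquad\text{and}\qquad Nk+y(\beta)+h(v).
\end{equation}
These indices are equal for a tree edge, and they differ by $\varphi(y)$ for the extra edge. Each appearance of a position $\hat u$ in an equation arises in this way from exactly one edge.

\paragraph{The case $\varphi(y)=0$}
The positions $\hat u$ form a component of $G(x)$, and this component is $g$. Since $x$ is not proportional to $g$, it is split. We take $N=6D$.

\paragraph{The case $f=|\varphi(y)|>0$}
We show that if $x$ is split, then so is $x-fg$. In the generic solution for $x$, call the $f$ positions starting at $\hat u$ the \emph{block} of $u$. As $f\leq D$, the blocks lie inside their variables and are disjoint. By~\eqref{eq:indices}, the two blocks of the edge with index $k$ occupy indices in $[Nk,N(k+1))$, so different edges use disjoint ranges. For a tree edge the two blocks are aligned. Therefore all blocks carry the same word $z$. For the extra edge they are adjacent, so the common value of the two sides has the factor $zz$ there.

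Delete all blocks from the values of the variables. For a tree edge both sides lose the same factor. For the extra edge $zz$ becomes $z$ on both sides. We obtain a solution with length vector $x-fg$, and all letters still occur in it, because $z$ does. So $G(x-fg)$ has at least as many components as $G(x)$. Furthermore, $\gcd(x-fg)$ divides $\varphi(x-fg)=\pm f$, and hence it divides $\gcd(x)$. By Lemma~\ref{lem:split}, $x-fg$ is split. We repeat this until $N<6D$.

In both cases the weight is at most $6D\wt g+\wt y\leq 7\wt g^2\wt y$.
\qed
\end{proof}

\subsection{Cones of dimension two}
We encode words by polynomials, as Saarela~\cite{Saa15} did for independent systems of equations. The matrices below consist of Fox derivatives~\cite{Fox}, and the polynomial $A$ is an analogue of the Alexander polynomial. Its degree turns out to be a linear function on the cone.

\begin{lemma}\label{lem:plane}
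Suppose that a system has a vector with all entries positive, that its cone is two-dimensional with generators $g,g'$, and that $\chi(g)=\chi(g')=0$. If $x=cg+c'g'$ is a split vector with exactly two components, then $\min(c,c')\leq 2$.
\end{lemma}
\begin{proof}
Let $\sigma$ be the generic solution for $x$, with letters $a,b$ and letter vectors $y,z$. These are linearly independent, so $x=y+z$ is interior to the cone. All entries of an interior point are positive. In particular, all entries of $g+g'$ are at least $1$. The cone spans the solution space of the length equations, so these have rank $|\Omega|-2$. We discard equations with empty sides.

Consider the graph on $\Omega$ with one edge per equation, joining the first variables of its two sides. Consider also the graph defined by the last variables. If one of them has a cycle, possibly a loop, then $G(x)$ contains $\min_X x_X$ disjoint copies of this cycle. But $G(x)$ has $2-\chi(x)=2$ independent cycles. So $\min(c,c')\leq\min_X x_X\leq 2$. From now on we assume that both graphs are forests.

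\paragraph{Two matrices}
For a word $u$ over $\{a,b\}$ put $t^u=t_a^{|u|_a}t_b^{|u|_b}$. Define an $e\times\Omega$ matrix $J$ and an $\Omega\times\{a,b\}$ matrix $T$ over $\mathbb Z[t_a,t_b]$ by
\[
J(j,X)=\sum_{U_j=\alpha X\beta}t^{\sigma(\alpha)}-\sum_{V_j=\alpha X\beta}t^{\sigma(\alpha)},
\qquad
T(X,d)=\sum_{\sigma(X)=udv}t^u .
\]
The equalities $\sigma(U_j)=\sigma(V_j)$ give $JT=0$. A bar will denote the substitution $t_a=t_b=t$. Let $\psi_a,\psi_b$ be the columns of $\bar T$. At $t=1$ they are $y$ and $z$.

Encode a function $\psi$ from the positions of $x$ to a field by the polynomials $\sum_i\psi(X,i)t^i$, for $X\in\Omega$. Then $\bar J\psi=0$ holds exactly when $\psi$ is constant on components, that is, when $\psi$ is a linear combination of $\psi_a$ and $\psi_b$.

Each of $a,b$ is the last letter of some $\sigma(X)$. Suppose that $b$ is not. Then $t\psi_b$ also encodes a function on the positions, and it lies in the kernel of $\bar J$. So it is a rational combination of $\psi_a$ and $\psi_b$. Setting $t=1$ determines the coefficients and gives $t\psi_b=\psi_b$, which is false. The letter $a$ is symmetric.

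It follows that $\psi_a(t_0)$ and $\psi_b(t_0)$ are linearly independent for every element $t_0$ of every field. Otherwise a nonzero combination of $\psi_a$ and $\psi_b$ is divisible by $t-t_0$. The quotient lies in the kernel of $\bar J$ and vanishes at the last position of every variable. So it vanishes on both components, a contradiction. We use this in two ways.
\begin{itemize}
\item Over $\mathbb C$, it says that the $2\times2$ minors of $\bar T$ have no common root.
\item For $t_0=1$, it says that $y,z$ are independent modulo every prime. Hence every vector of the system is an integer combination of $y$ and $z$.
\end{itemize}

\paragraph{A common factor}
At $t_a=t_b=0$ the matrix $J$ is an oriented incidence matrix of the forest of first variables, which has rank $e$. Since $JT=0$ and $T$ has rank two, $e\leq|\Omega|-2$. The rank of the length equations gives the opposite inequality. So $e=|\Omega|-2$, and the columns of $T$ span the kernel of $J$ over $\mathbb Q(t_a,t_b)$.

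Let $J_{XY}$ be the minor of $J$ that omits the columns $X,Y$, and let $T_{XY}$ be the minor of $T$ on the rows $X,Y$. The maximal minors of a matrix of full row rank are proportional, up to signs, to the complementary minors of a basis of its kernel. Let $A$ be the greatest common divisor of all $J_{XY}$ in $\mathbb Q[t_a,t_b]$. The quotients $J_{XY}/A$ are coprime, so there is a polynomial $Q$ with
\begin{equation}\label{eq:minors}
T_{XY}=\pm\, Q\cdot(J_{XY}/A)\quad\text{for all }X\neq Y .
\end{equation}
Then $\bar Q$ divides all $\bar T_{XY}$, so it is a nonzero constant. Moreover, $A(0,0)\neq0$, because some $J_{XY}(0,0)$ is nonzero.

\paragraph{The degree of $A$}
Fix $X,Y$ such that $\sigma(X)$ ends with $a$ and $\sigma(Y)$ ends with $b$. The forest of last variables has $|\Omega|-e=2$ trees. Adjacent variables end with the same letter, so $X$ and $Y$ lie in different trees. Thus its incidence matrix without the columns $X,Y$ has determinant $\pm1$.

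For an interior point $\xi=\xi_ay+\xi_bz$ of the cone, give $t_a$ and $t_b$ the real degrees $\xi_a$ and $\xi_b$. Then $t^{\sigma(\alpha)}$ has degree $\xi(\alpha)$. A term of $J(j,Z)$ has degree at most $\xi(U_j)-\xi_Z$. Equality holds exactly when the occurrence of $Z$ ends its side, and then the term is $\pm t^{\sigma(U_j)}/t^{\sigma(Z)}$. Consequently $J_{XY}$ has a unique monomial of highest degree, and this degree is
\[
\sum_j\xi(U_j)-\sum_{Z\neq X,Y}\xi_Z=\xi_X+\xi_Y-\chi(\xi)=\xi_X+\xi_Y .
\]
Highest-degree parts multiply, so the factor $A$ also has a unique monomial of highest degree. This monomial is locally constant in $\xi$. The interior of the cone is connected, so it is the same monomial $t_a^pt_b^q$ for all $\xi$.

Take $\xi=x$. Then $\bar J_{XY}$ has degree $x_X+x_Y$ and $\bar A$ has degree $p+q$. Since $\sigma(X)$ and $\sigma(Y)$ end with different letters, $\bar T_{XY}$ has degree $x_X+x_Y-2$. By~\eqref{eq:minors} we get $p+q=2$.

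Consider the linear form $\lambda(\xi)=p\xi_a+q\xi_b$. It takes integer values on vectors. It is positive on the interior of the cone, because $t_a^pt_b^q$ has higher degree there than the nonzero constant term of $A$. So $\lambda(g),\lambda(g')\geq 0$ and $\lambda(g+g')\geq1$. We conclude that $2=\lambda(x)\geq\min(c,c')$.
\qed
\end{proof}

\subsection{Proof of Lemma~\ref{lem:shorten}}
There are at least two generators, as $x$ is split. By Lemma~\ref{lem:split}, a vector with coprime entries is connected or split. So we may assume that all such vectors of weight at most $2H$ are connected, since otherwise we are done. This applies in particular to the generators.

If a generator $g$ has $\chi(g)>0$, apply Lemma~\ref{lem:twist} with any other generator as $y$. It gives a split vector of weight at most $7H^3$. So assume that $\chi\leq0$ on all generators.

\paragraph{At most one generator has $\chi=0$}
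Write $x$ as a nonnegative real combination of generators. Those with $\chi\neq 0$ have $\chi\leq-1$, so their coefficients add up to at most $B$. If no generator has $\chi=0$, then $\wt x\leq BH$. Otherwise let $g$ be that generator, and let $N$ be the integer part of its coefficient. Then $x=Ng+y$ for a vector $y$ with $\wt y\leq(B+1)H$. As $x$ is split, $y$ is not proportional to $g$. Lemma~\ref{lem:twist} gives a split vector of weight at most $14H^3B$.

\paragraph{Two generators $g,g'$ have $\chi=0$, and the cone has dimension at least three}
Let $g_0$ be the smallest nonzero vector on the ray of $g+g'$. It is connected, $\chi(g_0)=0$ and $\wt{g_0}\leq2H$. Let $\varphi$ be its form from Lemma~\ref{lem:twist}. Then $\varphi(g)=-\varphi(g')$. If both values are zero, put $y=g$. Otherwise take a generator $g''$ outside the plane of $g$ and $g'$. Exchanging $g$ and $g'$ if necessary, assume $\varphi(g)\varphi(g'')\leq0$, and put
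\[
y=|\varphi(g)|\,g''+|\varphi(g'')|\,g .
\]
In both cases $\varphi(y)=0$, the vector $y$ is not proportional to $g_0$, and $\wt y\leq4H^3$. Lemma~\ref{lem:twist} gives a split vector of weight at most $7\cdot(2H)^2\cdot4H^3=112H^5$.

\paragraph{Two generators $g,g'$ have $\chi=0$, and the cone has dimension two}
Replace $x$ by the sum of two of its components that are not proportional. This vector is split and has exactly two components. By Lemma~\ref{lem:plane} it equals $cg+c'g'$ with, say, $c'\leq2$. So it is of the form $\lfloor c\rfloor g+y$ for a vector $y$ with $\wt y\leq3H$, and $y$ is not proportional to $g$. Lemma~\ref{lem:twist} gives a split vector of weight at most $21H^3$.
\qed

\section{Applications}\label{sec:appl}
The length bound and the compression of solutions together determine the complexity of NonperiodicSat.

\begin{theorem}\label{thm:np}
It is \NP-complete to decide whether a system of constant-free word equations has a nonperiodic solution. The same holds for a single equation.
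\end{theorem}
\begin{proof}
Hardness, already for one equation, is due to Saarela~\cite{Saa20}. For membership, guess two variables $X,Y$ and run the algorithm of Proposition~\ref{prop:verify} on $E_{X,Y}$. It accepts only if $E$ has a nonperiodic solution. If $E$ has one, then by Theorem~\ref{thm:length} some $E_{X,Y}$ has a solution of length $2^{\Oh(n^3)}$. So there is an accepting run of polynomial length.
\qed
\end{proof}

Equivalently, it is \coNP-complete to decide whether a finite set of relations between words forces all these words to commute. We also obtain the exact complexity of two problems from~\cite{Saa25}.

\begin{corollary}
For each fixed $k\geq2$ it is \NP-complete to decide whether a given word $W$ can be mapped to a $k$th power by a nonperiodic morphism. It is also \NP-complete to decide whether $W$ can be mapped to a nonprimitive word by a nonperiodic morphism.
\end{corollary}
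\begin{proof}
Saarela~\cite{Saa25} proved that both problems are \NP-hard. He also reduced them to NonperiodicSat: regard the letters of $W$ as variables, and take the equation $W=X^k$ for the first problem and the system $W=X^2Y^3$, $XY=YX$ for the second. Membership in \NP{} follows from Theorem~\ref{thm:np}.
\qed
\end{proof}

\end{document}
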